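\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\Ss{{\mathbb S}}
\def\F{{\mathcal F}}
\def\M{{\mathcal M}}
\def\Rot{{\mathcal R}}
\def\DD{{\mathsf D}}
\def\PP{{\mathsf P}}
\def\tr{{\rm tr}\,}
\def\dv{{\rm div}\,}
\def\eps{\varepsilon}

\begin{document}

\title{Non-minimality of the melting hedgehog and absence of point defects in the Landau--de Gennes theory of nematic liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The melting hedgehog is known to be stable near the supercooling temperature and unstable in the deep nematic regime. We prove that it is not energy minimizing at \emph{any} temperature at or below the supercooling temperature: a compactly supported perturbation that opens it into a disclination ring lowers the energy. Where it is stable, it is therefore only metastable. We deduce that, at all these temperatures and for small elastic constant, Landau--de Gennes minimizers have no point defects in any given compact subset of the domain. Near each singularity of the limiting harmonic map they have a defect curve and a strongly biaxial core.
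\end{abstract}

\section{Introduction}

In the Landau--de Gennes theory a nematic liquid crystal is described by a field of $Q$-tensors, that is, of traceless symmetric $3\times3$ matrices. The model point defect of this theory is the \emph{melting hedgehog}
\begin{equation}\label{H}
H(x)=u(|x|)\,E\Big(\frac{x}{|x|}\Big),\qquad E(n):=\sqrt{\tfrac32}\,\big(n\otimes n-\tfrac13 Id\big),
\end{equation}
a radially symmetric equilibrium whose profile $u$ vanishes at the origin. Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ} proved that $H$ is stable near the supercooling temperature $T^*$. Their theorem leaves open whether $H$ \emph{minimizes} the energy there, as the Ginzburg--Landau vortex does. This question decides whether the defects of ground states can melt radially.

We answer it in the negative for every $T\le T^*$, and we draw the consequences for minimizers in general domains. The background is recalled in subsection \ref{ss:back}, and the results are stated in subsection \ref{ss:main}.

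\subsection{Physical background and motivation}\label{ss:back}

A director field of degree one cannot be extended continuously inside a sphere. A $Q$-tensor field can resolve this obstruction by melting at a point, or by exchanging eigenvalues along a curve surrounded by biaxial states. The second possibility, a small disclination ring, was proposed by Mori and Nakanishi \cite{MN} and by Penzenstadler and Trebin \cite{PT}. Computations in spherical droplets \cite{MG,HQZ} show both structures, as well as a ``split core'' whose defect set is a segment. Mkaddem and Gartland \cite{MG} found numerically that the passage from the hedgehog to the ring is of first order. One should thus not expect the second variation to locate it.

To our knowledge, all rigorous results in favour of the ring require very low temperatures. In that regime $H$ is unstable \cite{GM,Maj,INSZ}, minimizers do not vanish and are maximally biaxial somewhere \cite{CL,HMP}, and their biaxial regions have non-trivial topology \cite{DMP}. These proofs exploit the degeneration of the bulk potential to one that is minimized on $\Ss^4$. For the limiting $\Ss^4$-valued Dirichlet problem in a ball, Di Fratta, Slastikov and Zarnescu \cite{DSZ} recently proved that minimizers are axially symmetric and contain a defect circle. At a fixed temperature, Geng and Zarnescu \cite{GZ} showed that the core of a defect is described by an entire minimizer with hedgehog asymptotics. Whether this minimizer can be $H$ itself near $T^*$ was not known.

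\subsection{Main results}\label{ss:main}

Let $\mathcal S_0$ be the space of $Q$-tensors, with $|Q|^2=\tr Q^2$. The Landau--de Gennes energy density is
\[
\tfrac12|\nabla Q|^2-\tfrac{a^2}{2}|Q|^2-\tfrac{b^2}{3}\tr Q^3+\tfrac{c^2}{4}|Q|^4,\qquad b^2,c^2>0,
\]
where $a^2\ge0$ is proportional to $T^*-T$. Put $s_+=(b^2+\sqrt{b^4+24a^2c^2})/(4c^2)$. We measure $Q$ in units of $\sqrt{2/3}\,s_+$ and lengths in units of $(\frac23c^2s_+^2)^{-1/2}$. Up to a positive factor and an additive constant, the energy becomes
\begin{gather}
\F[Q;\Omega]=\int_\Omega\Big[\frac12|\nabla Q|^2+f_\kappa(Q)\Big]dx,\nonumber\\
f_\kappa(Q)=\frac\kappa2|Q|^2-\frac{1+\kappa}{3}\,\mathcal T(Q)+\frac14|Q|^4+\frac{1-2\kappa}{12},\label{f}
\end{gather}
where $\mathcal T(Q)=\sqrt6\,\tr Q^3\le|Q|^3$ and $\kappa=-3a^2/(2c^2s_+^2)$. As $a^2$ runs through $[0,\infty)$, the parameter $\kappa$ runs through $(-1,0]$. The supercooling temperature corresponds to $\kappa=0$. We have
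\begin{equation}\label{affine}
f_\kappa=(1+\kappa)f_0+|\kappa|f_{-1},\qquad f_\kappa(Q)\ge\tfrac1{12}(1-|Q|)^2,
\end{equation}
and $f_\kappa$ vanishes exactly on $\M=\{E(n):n\in\Ss^2\}$. The profile in \eqref{H} is the unique solution \cite{ODE} of
\begin{equation}\label{ode}
u''+\frac2ru'-\frac6{r^2}u=-u(1-u)(u-\kappa),\qquad u(0)=0,\quad u(\infty)=1 .
\end{equation}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $a^2\ge0$ and $b^2,c^2>0$ there exist $R>0$ and $V\in C_c^\infty(B_R;\mathcal S_0)$ such that
\[
\F[H+V;B_R]<\F[H;B_R].
\]
\end{theorem}

For small $a^2>0$, $H$ minimizes the energy on each bounded domain among $H^1$-small perturbations \cite[Corollary 1.4]{INSZ}. In that range the hedgehog is therefore metastable.

The conclusion persists under an elastic anisotropy that makes splay more costly than twist, as it is in common nematics.

\begin{proposition}\label{prop:aniso}
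Let $\ell\ge0$, and add $\frac\ell2|\dv Q|^2$ to the density of $\F$. The radial equilibrium of this energy is $H_\ell(x)=H(x/\sqrt{1+2\ell/3})$, and Theorem \ref{thm:main} holds for $H_\ell$.
\end{proposition}

We turn to minimizers in general domains. Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of a smooth field $Q$. Its \emph{defect set} is
\[
\Sigma(Q)=\{x:\lambda_1(x)=\lambda_2(x)\}.
\]
It contains the zeros of $Q$, and the leading eigenline of $Q$ is continuous outside it. Around an isolated point of $\Sigma(Q)$ this line field can be oriented. We call the point a \emph{point defect} if the resulting unit vector field has non-zero degree. The centre of $H$ is an example. For $Q\ne0$, biaxiality is measured by $\beta(Q)=1-\mathcal T(Q)^2/|Q|^6\in[0,1]$.

Let $\Omega\subset\RR^3$ be a smooth bounded domain and $Q_b\in H^1(\Omega;\M)$. Let $Q_\eps$ be any minimizer of
\[
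\F_\eps[Q;\Omega]=\int_\Omega\Big[\frac12|\nabla Q|^2+\frac1{\eps^2}f_\kappa(Q)\Big]dx
\]
with the boundary values of $Q_b$. Along subsequences $\eps_j\to0$, the minimizers converge in $H^1$ to a minimizing harmonic map $Q_*:\Omega\to\M$ \cite{MZ}.

\begin{theorem}\label{thm:defects}
Fix any $a^2\ge0$ and $b^2,c^2>0$.
\begin{enumerate}[(i)]
\item For each compact $K\subset\Omega$ there are $\eps_0,\eta_0>0$ such that, for $\eps<\eps_0$,
\[
|Q_\eps|+\eps|\nabla Q_\eps|\ge\eta_0\quad\text{on }K,
\]
and $Q_\eps$ has no point defect in $K$.
\item Let $Q_{\eps_j}\to Q_*$ in $H^1$, and let $B\subset\Omega$ be a ball centred at a singular point of $Q_*$. For all large $j$, the set $\Sigma(Q_{\eps_j})\cap B$ contains a non-constant analytic arc, and
\[
\sup\big\{\beta(Q_{\eps_j}(x)):x\in B,\ Q_{\eps_j}(x)\ne0\big\}=1 .
\]
\end{enumerate}
\end{theorem}

An \emph{entire minimizer} is a field on $\RR^3$ that minimizes $\F$ with respect to all compactly supported perturbations.

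\begin{corollary}\label{cor}
Fix any $a^2\ge0$ and $b^2,c^2>0$.
\begin{enumerate}[(i)]
\item For all large $R$, no minimizer of $\F[\cdot;B_R]$ with boundary values $E(x/R)$ is radially symmetric.
\item There is a non-constant entire minimizer $Q$ with $\F[Q;B_R]\le12\pi R$ for all $R$. It is not radially symmetric about any point, even after a rotation of its values.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not decide whether $H$ becomes minimizing between $T^*$ and the nematic--isotropic transition. Nor do we prove that the defect curve of a minimizer is a circle. Unlike \cite{CL,HMP}, which treat $T\to-\infty$, Theorem \ref{thm:defects} does not exclude zeros of $Q_\eps$ at which the gradient is non-zero.
\end{remark}

\subsection{Comparison with Ginzburg--Landau systems}

For Ginzburg--Landau maps $\RR^N\to\RR^N$, the radial vortex is the only non-constant entire minimizer up to symmetries. This is due to Mironescu \cite{Mir} for $N=2$, and to Millot and Pisante \cite{MP} for $N=3$ under linear energy growth. The radial solution is also the unique minimizer in every ball, by Chen, Liu, Wei and Yang \cite{CLWY} for $N=2$ and by Ignat and Nguyen \cite{IN} for all $N\geq2$.

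Corollary \ref{cor} shows that both statements fail for the Landau--de Gennes energy at every $T\le T^*$. They fail even where the linearized theory is the same as for the vortex, with a non-negative second variation whose kernel consists of translations. The arguments of \cite{Mir,MP} start from a zero of the map, which is forced by topology. A $Q$-tensor field need not vanish, and when it does, it need not vanish to the same order as $H$.

\subsection{Sketch of the method}

We use the following properties of the profile. They are proved in \cite{ODE} and collected in \cite[Theorem 1.6]{INSZ}, and we state them in our units.

\begin{theorem}[\cite{ODE}]\label{thm:ode}
The solution of \eqref{ode} is smooth on $[0,\infty)$ and increasing, with $u'(0)=0<u''(0)$. The function $\omega=ru'/u$ satisfies $0\le\omega\le2$, $\omega\le Cr^{-2}$, and
\begin{align*}
r^2(1-u)(u-\kappa)&\le3(2-\omega)(1+\omega),\\
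\big((1+\kappa)u-2\kappa\big)\,\omega&\ge2(1-u)(u-\kappa).
\end{align*}
\end{theorem}

For $a^2=0$ these inequalities follow by letting $a^2\downarrow0$. Indeed, in the original units the profiles lie above the one for $a^2=0$ \cite{ODE}, and so converge to it by uniqueness. In particular,
\begin{equation}\label{prof}
r^2u(1-u)\le\tfrac{27}4,\qquad \omega\ge1-u,\qquad 1-u=O(r^{-2}),\qquad u'=O(r^{-3}).
\end{equation}

There is no small parameter in Theorem \ref{thm:main}, so we compare two renormalized energies directly. They are very close. At $a^2=0$ our lower bound for $H$ is about $-170.4$, and our upper bound for the ring is about $-170.7$. Both must therefore be nearly sharp.

In Section \ref{sec:radial} we obtain the lower bound by using $u$ as the independent variable. The radial problem is then convex, and a single quartic polynomial serves as an almost optimal dual variable.

In Section \ref{sec:ring} we construct the ring. Its director is the one used by Mori and Nakanishi \cite{MN} for the Oseen--Frank energy, namely the normal to a family of confocal spheroids. We choose the eigenvalues so that the full Landau--de Gennes energy reduces to finite sums of rational numbers, which are displayed in the Appendix. An explicit comparison map verified in rational arithmetic is also used, for a different purpose, in \cite{DSZ}. By \eqref{affine}, the two cases $\kappa=0$ and $\kappa=-1$ cover all temperatures.

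To pass to general minimizers, we show in Section \ref{sec:zero} that an entire solution with a degenerate zero and the energy growth of $H$ is a rotation of $H$. This adapts the division trick of \cite{Mir,MP}, which was applied to uniaxial tensors at low temperature in \cite{HM,HMP}. The cubic term produces a contribution of the wrong sign, which we absorb by a correction. In Section \ref{sec:defects} we show that a point defect is always a degenerate zero, and we conclude by a blow-up argument as in \cite{CL,GZ}.

\section{A lower bound for the melting hedgehog}\label{sec:radial}

Let $\mathcal A$ be the class of Lipschitz maps $Q:\RR^3\to\mathcal S_0$ such that $Q-E(x/|x|)$ is $O(|x|^{-2})$ at infinity, with gradient $O(|x|^{-3})$. By \eqref{prof}, $H\in\mathcal A$. Since $\frac12|\nabla E(x/|x|)|^2=3|x|^{-2}$, the quantities
\[
\DD[Q]=\lim_{R\to\infty}\Big(\int_{B_R}\frac12|\nabla Q|^2dx-12\pi R\Big),\qquad
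\PP_\kappa[Q]=\int_{\RR^3}f_\kappa(Q)\,dx
\]
are finite on $\mathcal A$ for $-1\le\kappa\le0$. The dilation $Q\mapsto Q(\cdot/\rho)$ multiplies them by $\rho$ and $\rho^3$ respectively.

\begin{proposition}\label{prop:lower}
Let $u$ be a smooth non-decreasing function with $u(0)=0$, such that $Q=u(|x|)E(x/|x|)$ belongs to $\mathcal A$. Then
\[
(-\DD[Q])^3\le4\pi^4\cdot503\;\PP_0[Q],\qquad(-\DD[Q])^3\le4\pi^4\cdot231\;\PP_{-1}[Q].
\]
\end{proposition}

\begin{proof}
\emph{Step 1: duality.} Let $A(u)=2u-3u^3+u^4$, so that $A(0)=A(1)=0$. We use $\frac12r^2u'^2\ge rA(u)u'-\frac12A(u)^2$ and integrate the terms without $u'$ by parts. This gives
\[
-\frac{\DD[Q]}{4\pi}=\int_0^\infty\Big[3(1-u^2)-\frac12r^2u'^2\Big]dr\le\int_0^\infty r\,N(u)\,u'\,dr,
\]
where $N=6u-A-AA'$. With $v=1-u$ one finds
\[
N=u^3M,\qquad M=6+18v+12v^2-5v^3-4v^4\ge6\quad\text{on }[0,1].
\]
Next let $g_\kappa(u)=u(1-u)(u-\kappa)=-\frac{d}{du}f_\kappa(uE)$. An integration by parts gives
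\[
\frac{3\,\PP_\kappa[Q]}{4\pi}=\int_0^\infty r^3g_\kappa(u)\,u'\,dr .
\]
H\"older's inequality for the measure $u'\,dr$ now yields
\begin{equation}\label{holder}
(-\DD[Q])^3\le48\pi^2I_\kappa^2\,\PP_\kappa[Q],\qquad I_\kappa=\int_0^1N^{3/2}g_\kappa^{-1/2}\,du .
\end{equation}

\emph{Step 2: the two integrals.} We have
\[
I_0=\int_0^1u^{7/2}v^{-1/2}M^{3/2}du,\qquad I_{-1}=\int_0^1u^{7/2}v^{-1/2}M^{3/2}\sqrt{\frac u{1+u}}\,du .
\]
Let $S=(5+7v)/2\ge5/2$ and $\Delta=M-S^2=-\frac14+\frac12v-\frac14v^2-5v^3-4v^4$. Then
\[
M^{3/2}\le\frac{MS}2+\frac{M^2}{2S}=S^3+\frac32S\Delta+\frac{\Delta^2}{2S}\le S^3+\frac32S\Delta+\frac{\Delta^2}5=:\sum_{n=0}^8\Pi_nv^n,
\]
where
\[
80\,(\Pi_0,\dots,\Pi_8)=(1176,\,5291,\,7491,\,1861,\,-3347,\,-1704,\,432,\,640,\,256).
\]
The Beta integrals are $\int_0^1u^{7/2}v^{n-1/2}du=\frac{35\pi}{128}d_n$, with $d_0=1$ and $d_{n+1}=\frac{2n+1}{2n+10}d_n$. Explicitly,
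\[
(d_0,\dots,d_9)=\Big(1,\tfrac1{10},\tfrac1{40},\tfrac1{112},\tfrac1{256},\tfrac1{512},\tfrac{11}{10240},\tfrac{13}{20480},\tfrac{13}{32768},\tfrac{17}{65536}\Big).
\]
Hence $\sum\Pi_nd_n=23.6695\ldots$ and $\sum\Pi_nd_{n+1}=3.9531\ldots$ Moreover $\frac u{1+u}\le\frac{1+u}4\le\frac12(1-\frac v4)^2$. It follows that
\[
\frac{I_0}\pi\le\frac{35}{128}\cdot23.67<6.473,\qquad
\frac{I_{-1}}\pi\le\frac{35}{128\sqrt2}\Big(23.67-\frac{3.95}4\Big)<4.386 .
\]
Since $12\cdot6.473^2<503$ and $12\cdot4.386^2<231$, the result follows from \eqref{holder}.
\end{proof}

\section{A disclination ring of lower energy}\label{sec:ring}

The aim of this section is to beat both constants in Proposition \ref{prop:lower} with a single field.

\begin{proposition}\label{prop:ring}
There is $Q^\circ\in\mathcal A$ such that
\[
(-\DD[Q^\circ])^3>4\pi^4\cdot505\;\PP_0[Q^\circ],\qquad(-\DD[Q^\circ])^3>4\pi^4\cdot239\;\PP_{-1}[Q^\circ].
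\]
\end{proposition}

\subsection{Construction of the ring}

We use oblate spheroidal coordinates $s\ge0$, $|y|\le1$, $\varphi\in[0,2\pi)$:
\[
x_1+ix_2=\sqrt{(1+s^2)(1-y^2)}\;e^{i\varphi},\qquad x_3=sy .
\]
Let $n,m,e$ be the orthonormal vectors in the directions of increasing $s,y,\varphi$. Put
\[
\sigma=\frac1{1+s^2},\qquad X=\frac{1-y^2}{1+s^2},\qquad h^2=s^2+y^2=\frac{1-X}\sigma .
\]
Then $0\le X\le\sigma\le1$ and $dx=h^2\,ds\,dy\,d\varphi$. The set $\{X=1\}$ is the unit circle of the plane $x_3=0$, and $\{X=0\}$ is the vertical axis. Define
\begin{equation}\label{Phi}
\Phi=-12X^2+60X^3-30X^4+(1-X)\,\sigma\,(2+9X-2\sigma)
\end{equation}
and
\begin{equation}\label{ring}
Q^\circ=p\,E(n)-\frac q2\,E(e),\qquad p=1-\phi,\quad\phi=\frac\Phi{18},\quad q=\frac58X^{7/2}.
\end{equation}
Note that $p$ is divisible by $1-X$:
\begin{equation}\label{pfac}
18p=(1-X)\big[18+18X+30X^2-30X^3-\sigma(2+9X-2\sigma)\big].
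\end{equation}

The field $Q^\circ$ is continuous. Indeed, $p$ vanishes on the circle, where $n$ is undefined, and $q$ vanishes on the axis, where $e$ is undefined. Across the disc $\{s=0\}$ the vector $n$ only changes sign. On the circle $Q^\circ=-\frac5{16}E(e)$, so the circle is a disclination ring.

\subsection{Proof of Proposition \ref{prop:ring}}

\emph{Step 1: the elastic density.} The eigenvalues of $\sqrt6\,Q^\circ$ along $n,m,e$ are $2p+\frac q2$, $-p+\frac q2$ and $-p-q$. For functions $F,G$ of $(X,\sigma)$ we have
\begin{align*}
\Gamma(F,G):=h^2\,\nabla F\cdot\nabla G&=(1+s^2)\,\partial_sF\,\partial_sG+(1-y^2)\,\partial_yF\,\partial_yG\\
&=4(1-\sigma)(XF_X+\sigma F_\sigma)(XG_X+\sigma G_\sigma)+4X(\sigma-X)F_XG_X .
\end{align*}
The angle $\Theta$ between $n$ and the vertical satisfies $\tan\Theta=s\sqrt{1-y^2}\,/\,(y\sqrt{1+s^2})$. With $\varrho^2=x_1^2+x_2^2$, the squared rates of rotation of the frame in the planes $(n,m)$, $(n,e)$ and $(m,e)$ are
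\[
|\nabla\Theta|^2=\frac{1-\sigma+X}{h^2(1-X)},\qquad\frac{\sin^2\Theta}{\varrho^2}=\frac{1-\sigma}{h^2},\qquad\frac{\cos^2\Theta}{\varrho^2}=\frac{\sigma-X}{h^2X}.
\]
In $\frac12|\nabla Q^\circ|^2$ they are multiplied by the squared eigenvalue gaps, which are $\frac32p^2$, $\frac38(2p+q)^2$ and $\frac38q^2$. We add half the sum of the squared gradients of the eigenvalues, and obtain
\begin{align}
d:=\frac{h^2}2|\nabla Q^\circ|^2={}&\frac12\Gamma(\phi,\phi)-\frac14\Gamma(\phi,q)+\frac32\,p^2\,\frac{2-2\sigma+\sigma X}{1-X}+\frac32\,pq\,(1-\sigma)\nonumber\\
&+\frac18\Gamma(q,q)+\frac38\,q^2\,\frac{\sigma(1-X)}X .\label{d}
\end{align}

Each of $1-\sigma$, $\sigma-X$ and $1-X$ is at most $h^2$. Together with \eqref{pfac} this gives $d\le Ch^2$, so $Q^\circ$ is Lipschitz. At infinity, $\sigma=O(|x|^{-2})$ and $\nabla\sigma=O(|x|^{-3})$. Also $X=\sigma^2\varrho^2$, and $n$ is parallel to $x-\sigma(x_1,x_2,0)$. Hence $Q^\circ\in\mathcal A$.

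\medskip
\emph{Step 2: the bulk density.} From the eigenvalues,
\[
|Q^\circ|^2=p^2+\tfrac12pq+\tfrac14q^2,\qquad\mathcal T(Q^\circ)=p^3+\tfrac34p^2q-\tfrac38pq^2-\tfrac18q^3 .
\]
Inserting these in \eqref{f}, we find
\begin{align}
f_0(Q^\circ)={}&\tfrac12\phi^2-\tfrac23\phi^3+\tfrac14\phi^4-\tfrac14(\phi-2\phi^2+\phi^3)\,q\nonumber\\
&+\big(\tfrac5{16}-\tfrac12\phi+\tfrac3{16}\phi^2\big)q^2+\big(\tfrac5{48}-\tfrac1{16}\phi\big)q^3+\tfrac1{64}q^4,\label{f0}\\
f_{-1}(Q^\circ)={}&\phi^2-\phi^3+\tfrac14\phi^4-\tfrac14(2\phi-3\phi^2+\phi^3)\,q\nonumber\\
&+\big(\tfrac1{16}-\tfrac38\phi+\tfrac3{16}\phi^2\big)q^2+\tfrac1{16}(1-\phi)\,q^3+\tfrac1{64}q^4.\label{f1}
\end{align}

\emph{Step 3: integration.} Set $\langle F\rangle=\frac2\pi\int_0^\infty\!\int_0^1F\,dy\,ds$. The spheroid $\{s<R\}$ lies between $B_R$ and $B_{\sqrt{R^2+1}}$. Therefore
\[
\DD[Q^\circ]=2\pi^2\langle d-3\rangle,\qquad\PP_\kappa[Q^\circ]=2\pi^2\langle h^2f_\kappa(Q^\circ)\rangle .
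\]
By \eqref{pfac}--\eqref{f1}, these integrands are finite sums of monomials $X^\alpha\sigma^j$ with rational coefficients, $2\alpha,j\in\mathbb Z$ and $\alpha+j\ge1$. Each monomial integrates to a product of two Beta functions, and
\begin{equation}\label{mom}
\langle X^\alpha\sigma\rangle=\frac1{2\alpha+1},\qquad
\langle X^\alpha\sigma^{j+1}\rangle=\frac{2\alpha+2j-1}{2\alpha+2j}\,\langle X^\alpha\sigma^j\rangle\quad(\alpha+j\ge1).
\end{equation}
The resulting sums are evaluated in the Appendix:
\begin{equation}\label{values}
\begin{gathered}
\langle d-3\rangle=-1.7701\ldots,\\
\langle h^2f_0(Q^\circ)\rangle=0.01096\ldots,\qquad\langle h^2f_{-1}(Q^\circ)\rangle=0.02313\ldots
\end{gathered}
\end{equation}
Since $1.77^3/0.01097>505$ and $1.77^3/0.02314>239$, the proposition is proved.\qed

\subsection{Proof of the main theorem}

Fix $\kappa\in(-1,0]$ and put
\[
\gamma=\frac{1+\kappa}{503}+\frac{|\kappa|}{231},\qquad\gamma^\circ=\frac{1+\kappa}{505}+\frac{|\kappa|}{239}<\gamma .
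\]
By \eqref{affine} and Proposition \ref{prop:lower},
\[
\DD[H]+\PP_\kappa[H]\ge\min_{\delta\ge0}\Big(-\delta+\frac{\gamma\,\delta^3}{4\pi^4}\Big)=-\frac{4\pi^2}{\sqrt{27\gamma}} .
\]
By \eqref{affine} and Proposition \ref{prop:ring}, a suitable dilation $Q=Q^\circ(\cdot/\rho)$ satisfies
\[
\DD[Q]+\PP_\kappa[Q]\le-\frac{4\pi^2}{\sqrt{27\gamma^\circ}} .
\]
Hence $\lim_{R\to\infty}\big(\F[Q;B_R]-\F[H;B_R]\big)<0$.

Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and set $V_R=\chi(\cdot/R)(Q-H)$. Both $Q$ and $H$ belong to $\mathcal A$. So on $B_R\setminus B_{R/2}$ the energy densities of $H+V_R$ and of $Q$ equal $3|x|^{-2}+O(R^{-4})$. It follows that
\[
\F[H+V_R;B_R]=\F[Q;B_R]+O(R^{-1})<\F[H;B_R]
\]
for large $R$. Mollifying $V_R$ completes the proof.\qed

\subsection{Proof of Proposition \ref{prop:aniso}}

For a radial field $Q=u(r)E(x/r)$ we have $\dv Q=\sqrt{2/3}\,(u'+3u/r)\,x/r$. Hence the traceless symmetric part of $\nabla\dv Q$ equals $\frac23\Delta Q$. This shows that $H_\ell$ is an equilibrium, and that
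\[
\int\dv H_\ell\cdot\dv V=\frac23\int\nabla H_\ell\cdot\nabla V\qquad\text{for }V\in C_c^\infty(\RR^3;\mathcal S_0).
\]
Moreover $\int|\dv V|^2\le\frac23\int|\nabla V|^2$, by Plancherel's theorem and the bound $|B\xi|^2\le\frac23|B|^2|\xi|^2$ for $B\in\mathcal S_0$. The change of energy from $H_\ell$ to $H_\ell+V$ is therefore at most the corresponding change for the density $\frac12(1+\frac23\ell)|\nabla Q|^2+f_\kappa(Q)$. After a dilation, Theorem \ref{thm:main} provides a $V$ for which the latter is negative.\qed

\section{Solutions with a degenerate zero}\label{sec:zero}

From now on $\kappa\in(-1,0]$ is fixed and $k=1+\kappa\in(0,1]$. The Euler--Lagrange system of $\F$ is
\begin{equation}\label{EL}
\Delta Q=\kappa Q-\tfrac k3\,D\mathcal T(Q)+|Q|^2Q,
\end{equation}
where $D$ denotes the gradient in $\mathcal S_0$.

\begin{proposition}\label{prop:rigid}
Let $Q$ solve \eqref{EL} on $\RR^3$, with $|Q|\le1$ and $\F[Q;B_R]\le12\pi R$ for all $R>0$. If $Q(0)=0$ and $\nabla Q(0)=0$, then $Q=\Rot H\Rot^t$ for some $\Rot\in SO(3)$. In particular, $Q$ is not an entire minimizer.
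\end{proposition}

We first need an inequality for the profile.

\begin{lemma}\label{lem:prof}
For all $r>0$, we have $r^2\,(k-\frac32u)_+^2<2(1+\omega)(1+2\omega)$.
\end{lemma}

\begin{proof}
We may assume that $k=1$ on the left-hand side and that $u\le\frac23$. If $u\ge\frac12$, then $r^2\le\frac{27}4\cdot\frac92$ by \eqref{prof}. The left-hand side is then at most $\frac{243}{128}<2$.

Suppose that $u\le\frac12$. At the radius $r_1$ where $u=\frac12$, \eqref{prof} gives $r_1^2\le27$. Since $\omega\le2$, the quotient $r^2/u$ is non-decreasing, and so $r^2\le54u$. The left-hand side is at most $54u(1-\frac32u)^2\le\frac{16}3$. The right-hand side is at least $6$, because $\omega\ge1-u\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
\emph{Step 1: division by the profile.} Write $x=r\theta$ with $r=e^t$ and $\theta\in\Ss^2$. Put $Z=Q/u$ and $z=|Z|$. By \eqref{ode} and \eqref{EL},
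\begin{equation}\label{Z}
Z_{tt}+(1+2\omega)Z_t+\Delta_{\Ss^2}Z+6Z=DU(t,Z),
\end{equation}
where
\[
U(t,Z)=kr^2u\Big(\frac{z^2}2-\frac{\mathcal T(Z)}3-\frac16\Big)+\frac{r^2u^2}4(1-z^2)^2 .
\]
With $\Psi(z)=(1-z)^2(1+2z)\ge0$ and $\zeta=r^2u(\frac u4-\frac k6)$, this can be rewritten as
\[
U=\zeta\,\Psi(z)+\frac{r^2u^2}4\,z^2(1-z)^2+\frac k3\,r^2u\,\big(z^3-\mathcal T(Z)\big).
\]

\emph{Step 2: a monotone quantity.} Let $\zeta_\pm=\max(\pm\zeta,0)$, and define the locally Lipschitz function
\[
\mathcal K(t)=\int_{\Ss^2}\Big[\frac12|\nabla_{\Ss^2}Z|^2-3z^2-\frac12|Z_t|^2+U(t,Z)+\zeta_-\Psi(z)\Big]d\theta .
\]
Using \eqref{Z}, we get for a.e.\ $t$
\begin{align*}
\mathcal K'=\int_{\Ss^2}\Big[&(1+2\omega)|Z_t|^2+\zeta_-\,\partial_t\Psi(z)+\frac{1+\omega}2\,r^2u^2z^2(1-z)^2\\
&+(\zeta_+)'\,\Psi(z)+\frac k3(2+\omega)\,r^2u\,\big(z^3-\mathcal T(Z)\big)\Big]d\theta .
\end{align*}
The terms on the second line are non-negative, since $\zeta_+$ is non-decreasing. On the first line,
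\[
\zeta_-|\partial_t\Psi(z)|\le r^2u\,(k-\tfrac32u)_+\;z|1-z|\;|Z_t| .
\]
By Lemma \ref{lem:prof}, the first line is bounded below by a positive definite quadratic form in $|Z_t|$ and $z|1-z|$. Hence $\mathcal K$ is non-decreasing. If it is constant, then
\begin{equation}\label{eq}
Z_t=0,\qquad z(1-z)=0,\qquad\mathcal T(Z)=z^3 .
\end{equation}

\emph{Step 3: the limit $t\to-\infty$.} The field $Q$ vanishes to second order at $0$, and $\Delta Q(0)=0$ by \eqref{EL}. So the quadratic Taylor polynomial of $Q$ is harmonic. As $u''(0)>0$, the map $Z(t,\cdot)$ converges in $C^1(\Ss^2)$ to a map whose entries are spherical harmonics of degree two, and $Z_t\to0$. Therefore $\mathcal K(-\infty)=0$.

\medskip
\emph{Step 4: the limit $t\to+\infty$.} A direct computation gives
\[
U=\frac{r^2}{u^2}\Big[f_\kappa(Q)-f_\kappa(H)+\frac12(1-u)(u-\kappa)(|Q|^2-u^2)\Big]\le\frac{r^2}{u^2}f_\kappa(Q)+O(r^{-2}),
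\]
where we used $|Q|\le1$ and \eqref{prof}. Since $\zeta_-=0$ for large $r$, we obtain
\[
u^2\,\mathcal K\le J(r)+O(r^{-2}),\qquad J(r):=\int_{\Ss^2}\Big[\frac{r^2}2|\nabla Q|^2+r^2f_\kappa(Q)-3|Q|^2\Big]d\theta .
\]
By \eqref{affine}, $\int_{B_R}(1-|Q|)^2\le CR$. Hence $\frac1R\int_0^R\int_{\Ss^2}|Q|^2\,d\theta\,dr\to4\pi$. The energy bound then gives
\[
\limsup_{R\to\infty}\frac1R\int_0^RJ(r)\,dr\le0 .
\]
As $\mathcal K$ is non-decreasing and $\mathcal K(-\infty)=0$, this forces $\mathcal K\equiv0$.

\medskip
\emph{Step 5: conclusion.} By \eqref{eq}, $Z$ depends only on $\theta$, and either $Z\equiv0$ or $Z$ takes values in $\M$. The first case violates the energy bound, because $f_\kappa(0)>0$. So $Z=E(n)$ for a smooth map $n:\Ss^2\to\Ss^2$, and $-\Delta_{\Ss^2}Z=6Z$ by Step 3. Thus $n$ is harmonic and $|\nabla n|^2=\frac13|\nabla Z|^2=2$. Harmonic maps from $\Ss^2$ are weakly conformal, so $n$ is an isometry and $Q=\Rot H\Rot^t$. The last assertion follows from Theorem \ref{thm:main}, since $\F$ is invariant under $Q\mapsto\Rot Q\Rot^t$.
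\end{proof}

\section{The defects of minimizers}\label{sec:defects}

\subsection{Point defects are degenerate zeros}

The next lemma uses no equation.

\begin{lemma}\label{lem:top}
If $x_0$ is a point defect of a smooth field $Q$, then $Q(x_0)=0$ and $\nabla Q(x_0)=0$.
\end{lemma}

\begin{proof}
Take $x_0=0$, and let $n$ be a continuous unit leading eigenvector of $Q$ in a punctured ball around $0$. If $Q(0)\ne0$, then $\lambda_3(0)$ is simple. Near $0$ the vector $n$ then avoids the corresponding eigenline, so it has degree zero. Hence $Q(0)=0$.

Suppose that $\nabla Q(0)\ne0$. We choose coordinates so that $B=\partial_3Q(0)\ne0$. Reversing $x_3$ if necessary, we may assume that the largest eigenvalue of $B$ is simple. Let $e$ be a corresponding unit eigenvector. By compactness there is $\eta>0$ such that, whenever $|B'-B|\le\eta$ and $|v|=1$,
\begin{equation}\label{near}
e\cdot B'e>0,\qquad\text{and}\qquad v\cdot B'v\ge e\cdot B'e\ \Longrightarrow\ |v\cdot e|>\tfrac12 .
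\end{equation}
Consider the cylinder $C=\{x_1^2+x_2^2\le\delta^4,\ |x_3|\le\delta\}$. For small $\delta$ we have $|\partial_3Q-B|\le\eta$ in $C$, and $|Q/x_3-B|\le\eta$ on its top and bottom faces. By \eqref{near}, we can choose the sign of $n$ so that $n\cdot e>\frac12$ on the top face. On the bottom face $e\cdot Qe<0$, so that $n\ne\pm e$ there.

Assume that $n(x)=-e$ at a point $x$ of the lateral boundary. Let $x'\in\partial C$ lie vertically above $x$, and put $v=n(x')$. Then
\[
v\cdot Q(x')v\ge e\cdot Q(x')e,\qquad v\cdot Q(x)v\le e\cdot Q(x)e .
\]
Subtracting, we get $v\cdot B'v\ge e\cdot B'e$, where $B'$ is the mean of $\partial_3Q$ on the segment $[x,x']$. By \eqref{near}, $|n(x')\cdot e|>\frac12$ for all such $x'$. By continuity, $n\cdot e<-\frac12$ all the way up to the top face, which is false.

Thus $n$ omits the value $-e$ on $\partial C$ and has degree zero, a contradiction.
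\end{proof}

\subsection{Proof of Theorem \ref{thm:defects}}

We use the following standard facts.

\begin{enumerate}[(a)]
\item The minimizer $Q_\eps$ is real analytic in $\Omega$, with $|Q_\eps|\le1$, and $|\nabla Q_\eps|\le C/\eps$ on compact subsets. The quantity $r^{-1}\F_\eps[Q_\eps;B_r(x)]$ is non-decreasing in $r$; see \cite{MZ}.
\item Every sequence $\eps\to0$ has a subsequence along which $Q_{\eps}\to Q_*$ strongly in $H^1$ and $\eps^{-2}\int_\Omega f_\kappa(Q_\eps)\to0$, where $Q_*$ is a minimizing harmonic map into $\M$. This follows by comparing $Q_\eps$ with $\M$-valued fields, as in \cite[Lemma 3]{MZ}.
\item On each ball, $Q_*=E(n_*)$ for a minimizing harmonic map $n_*$ into $\Ss^2$ \cite{BZ}. Its singular points are isolated \cite{SU}, and its tangent maps at them are of the form $\pm\Rot x/|x|$ \cite{BCL}. Hence $n_*$ has degree $\pm1$ around each singular point. Since $|\nabla Q_*|^2=3|\nabla n_*|^2$, at every $x_*\in\Omega$ we have
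\[
\lim_{\delta\to0}\frac1\delta\int_{B_\delta(x_*)}\frac12|\nabla Q_*|^2\in\{0,12\pi\}.
\]
\end{enumerate}
We write $Q_j$ for $Q_{\eps_j}$.

\medskip
\emph{Step 1: blow-up.} Let $x_j\to x_*\in\Omega$ and $Q_j\to Q_*$. By elliptic estimates, a subsequence of the maps $Q_j(x_j+\eps_j\,\cdot)$ converges in $C^2_{loc}(\RR^3)$ to a solution $Q$ of \eqref{EL} with $|Q|\le1$. Minimality passes to the limit, so $Q$ is an entire minimizer. By (a) and (b), for all $R>0$ and small $\delta>0$,
\[
\frac1R\F[Q;B_R]\le\lim_{j\to\infty}\frac1\delta\F_{\eps_j}[Q_j;B_\delta(x_j)]=\frac1\delta\int_{B_\delta(x_*)}\frac12|\nabla Q_*|^2 .
\]
By (c), $\F[Q;B_R]\le12\pi R$. Proposition \ref{prop:rigid}, applied to the translates of $Q$, shows that $Q$ and $\nabla Q$ have no common zero. (The bound $12\pi R$ holds about every centre, by the same argument.)

\medskip
\emph{Step 2: proof of (i).} If the lower bound fails, there are $\eps_j\to0$ and $x_j\in K$ with $|Q_j(x_j)|+\eps_j|\nabla Q_j(x_j)|\to0$. The blow-up limit then has $Q(0)=0$ and $\nabla Q(0)=0$, contradicting Step 1. The absence of point defects follows from Lemma \ref{lem:top}.

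\medskip
\emph{Step 3: a sphere of degree one.} To prove (ii), it suffices to show that every subsequence has a further subsequence along which the conclusions hold. By Fubini's theorem and (b), we can find such a subsequence and a smaller concentric ball $B'$ with the following properties. The ball $\overline{B'}$ contains no other singular point, $Q_j\to Q_*$ in $H^1(\partial B')$, and $\eps_j^{-2}\int_{\partial B'}f_\kappa(Q_j)\to0$.

The gradient bound in (a) then implies that ${\rm dist}(Q_j,\M)\to0$ uniformly on $\partial B'$. Let $n_j$ be a continuous leading eigenvector of $Q_j$ on $\partial B'$. Since $E(n_j)$ is the nearest-point projection of $Q_j$ onto $\M$, we have $E(n_j)\to Q_*$ in $H^1(\partial B')$. After a choice of signs, $n_j\to n_*$ in $H^1(\partial B')$. Thus $\deg n_j=\pm1$ for large $j$. We fix such a $j$, large enough for (i) to hold on $\overline{B'}$.

\medskip
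\emph{Step 4: the defect curve.} Suppose that $\Sigma(Q_j)\cap\overline{B'}$ is finite. Its complement in $\overline{B'}$ is simply connected, so $n_j$ extends to it as a continuous leading eigenvector. By additivity of the degree there is a point defect in $B'$, contrary to (i).

Hence $\Sigma(Q_j)\cap\overline{B'}$ is infinite, and it has an accumulation point in $B'$. The set
\[
\Sigma(Q_j)=\{\mathcal T(Q_j)\le0,\ \mathcal T(Q_j)^2=|Q_j|^6\}
\]
is semianalytic. By the curve selection lemma \cite{Loj}, it contains a non-constant analytic arc starting at that point.

\medskip
\emph{Step 5: biaxiality.} We first note that every component $G$ of $\{Q_j\ne0\}\cap B'$ reaches $\partial B'$. Otherwise $Q_j=0$ on $\partial G$, and replacing $Q_j$ by $\Rot Q_j\Rot^t$ in $G$ gives another minimizer. This minimizer is analytic and agrees with $Q_j$ on an open set, so it equals $Q_j$. Then the values of $Q_j$ in $G$ commute with all rotations, and hence vanish, which is absurd.

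Let $\tau(Q)=\mathcal T(Q)/|Q|^3$, and suppose that $|\tau(Q_j)|\ge\eta>0$ on $\{Q_j\ne0\}\cap B'$. As $\tau(Q_j)>0$ near $\partial B'$, we get $\tau(Q_j)\ge\eta$ on this whole set. Take $x\in\Sigma(Q_j)\cap B'$. If $Q_j(x)\ne0$, then $\tau(Q_j(x))=-1$, which is excluded. So $Q_j(x)=0$, and by (i) there is a direction $\xi$ with $\partial_\xi Q_j(x)\ne0$. But then
\[
\tau\big(Q_j(x\pm s\xi)\big)\to\pm\tau\big(\partial_\xi Q_j(x)\big)\qquad\text{as }s\downarrow0,
\]
and these two limits cannot both be positive. Hence $\inf|\tau(Q_j)|=0$. Since $\beta=1-\tau^2$, the proof is complete.\qed

\subsection{Proof of Corollary \ref{cor}}

A smooth radially symmetric field, and any rotation of its values, vanishes at its centre together with its gradient. So (i) follows from Theorem \ref{thm:defects}(i), applied with $\Omega=B_1$, $Q_b=E(x/|x|)$ and $\eps=1/R$.

For these data $Q_*=Q_b$ by \cite{BCL}, and this map is singular at $0$. By Theorem \ref{thm:defects}(ii) there are points $x_j\in\Sigma(Q_j)\cap B_{1/2}$. Let $Q$ be the blow-up limit at these points, as in Step 1 above. It is an entire minimizer with $\F[Q;B_R]\le12\pi R$. Since $0\in\Sigma(Q)$, we have $f_\kappa(Q(0))>0$, so the energy bound prevents $Q$ from being constant. Finally, $Q$ and $\nabla Q$ have no common zero, so $Q$ is not radially symmetric. This proves (ii).\qed

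\appendix
\section{Evaluation of the energy of the ring}

We prove \eqref{values}. Throughout, $X=t^2$, and $[c_0,c_1,\dots]$ stands for $c_0+c_1X+\cdots$. Decomposing \eqref{mom} into partial fractions gives $\langle X^\alpha\sigma^j\rangle=\int_0^1t^{2\alpha}\mu_j\,dt$, where
\begin{gather*}
\mu_{-1}=\frac{[3,2,3]}{8X^2},\quad\mu_0=\frac{[1,1]}{2X},\quad\mu_1=1,\quad\mu_2=t,\quad\mu_3=\frac t2[1,1],\quad\mu_4=\frac t8[3,2,3],\\
\mu_5=\frac t{16}[5,3,3,5],\qquad\mu_6=\frac t{128}[35,20,18,20,35],\\
\mu_7=\frac t{256}[63,35,30,30,35,63].
\end{gather*}
We write $F\leadsto N$ when $N(t)$ is obtained from $F$ by replacing each $\sigma^j$ with $\mu_j$. In that case $\langle F\rangle=\int_0^1N\,dt$, and $N$ is a Laurent polynomial that is integrated term by term. The decimals below are roundings of rational numbers, with an error of less than one unit in the last digit.

\subsection*{The elastic energy}

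From \eqref{Phi} and \eqref{pfac} we obtain
\begin{align*}
F_1:=\Gamma(\Phi,\Phi)\leadsto{}&96X^2[-4,40,-281,1745,-3300,2400,-600]\\
&+t\,[4,181,-1308,10964,-47224,60423,-23040],\\
F_2:=\Gamma(\Phi,X^{7/2})\leadsto{}&14t^7\big([2,-17,195,-300,120]+t\,[4,-28,24]\big),\\
F_3:=18p\,X^{7/2}(1-\sigma)\leadsto{}&t^5[9,-11,-1,-27,45,-15]+t^8[3,5,-8],
\end{align*}
and
\begin{align*}
F_4:={}&(18p)^2\,\frac{2-2\sigma+\sigma X}{1-X}-648\\
\leadsto{}&12\,[-39,9,-161,169,-77,255,-435,300,-75]\\
&+\tfrac t4\,[874,2229,-496,-1636,-6378,7327,-1920].
\end{align*}
Their integrals are
\[
\langle F_1\rangle=172.9487,\quad\langle F_2\rangle=8.6320,\quad\langle F_3\rangle=0.2243,\quad\langle F_4\rangle=-431.9692 .
\]
The last two terms of \eqref{d} add up to $\frac{13}2\cdot\frac{25}{64}\,\sigma X^6(1-X)$, whose integral is $\frac5{192}$. Therefore
\[
\langle d-3\rangle=\frac{\langle F_1\rangle}{648}-\frac{5\langle F_2\rangle}{576}+\frac{5\langle F_3\rangle}{96}+\frac{\langle F_4\rangle}{216}+\frac5{192}=-1.77017 .
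\]

\subsection*{The bulk energy}

We have $\sigma^{i-1}(2+9X-2\sigma)^i\leadsto\nu_i$, where $\nu_0=\mu_{-1}$ and
\begin{gather*}
\nu_1=\frac{[2,7,9]}{2X},\qquad\nu_2=[4,36,81]-t\,[6,34],\qquad\nu_3=\frac t2[5,66,339,1048],\\
\nu_4=\frac t{16}[7,215,2454,14606,61675,26019].
\end{gather*}
Let $\Phi_0=X^2[-12,60,-30]$. The binomial formula gives
\[
h^2\Phi^j\leadsto N_j=\sum_{i=0}^j\binom ji\Phi_0^{\,j-i}(1-X)^{i+1}\nu_i .
\]
Explicitly,
\begin{align*}
N_0={}&[3,-1,1,-3]/(8X^2),\\
N_1={}&[4,-12,90,-103,81,-105,45]/(4X),\\
N_2={}&\tfrac12[8,0,246,-1082,3774,-5766,5475,-4905,2925,-675]\\
&+t\,[-6,-16,84,-96,34],\\
N_3={}&X^2[-144,288,180,15912,-75294,196758,-308070,322920,\\
&\qquad-267975,169425,-64125,10125]\\
&+\tfrac t2[5,46,537,-940,-13145,45030,-55981,30568,-6120],\\
N_4={}&54X^4[64,-384,-288,-320,40784,-178416,412300,-624340,\\
&\qquad675900,-564300,367625,-169875,46875,-5625]\\
&+\tfrac t{16}[7,180,-471,-3648,-28674,579816,2195274,-24412320,\\
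&\qquad67018347,-87455932,60220701,-21050880,2937600].
\end{align*}
The numbers $\langle h^2\phi^jX^{7l/2}\rangle=18^{-j}\int_0^1t^{7l}N_j\,dt$, for $2\le j+l\le4$, are as follows.
\[
\begin{array}{c|ccccc}
 & j=0 & j=1 & j=2 & j=3 & j=4\\\hline
l=0 & & & 0.0389914 & 0.0157383 & 0.0091321\\
l=1 & & 0.0181465 & 0.0097925 & 0.0062725 & \\
l=2 & 0.0107500 & 0.0065650 & 0.0045097 & & \\
l=3 & 0.0046402 & 0.0033627 & & & \\
l=4 & 0.0025839 & & & &
\end{array}
\]
We insert them in \eqref{f0} and \eqref{f1}. With $\vartheta=\frac58$ this gives
\begin{align*}
10^6\langle h^2f_0(Q^\circ)\rangle&=11286.6-1208.5\,\vartheta+922.4\,\vartheta^2+273.2\,\vartheta^3+40.4\,\vartheta^4=10964,\\
10^6\langle h^2f_{-1}(Q^\circ)\rangle&=25536.2-3297.0\,\vartheta-944.4\,\vartheta^2+79.8\,\vartheta^3+40.4\,\vartheta^4=23132,
\end{align*}
with errors smaller than $1$. This proves \eqref{values}.

\end{document}
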